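\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}[Le]{Definition}
\newtheorem{St}[Le]{Proposition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Le]{Corollary}
\newtheorem{Rem}[Le]{Remark}
\newtheorem{Ex}[Le]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Fr}{\mathfrak{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\scp}[2]{\langle{#1},{#2}\rangle}
\newcommand{\eq}[1]{\begin{equation}#1\end{equation}}
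\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\M}{M}

\title{Trace Hardy--Littlewood--Sobolev inequality for $p=1$\\ and the dimension of constrained measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\WW$ be a closed translation and dilation invariant space of vector-valued tempered distributions on $\R^d$, and let $\kappa$ be the infimum of the Hausdorff dimensions of the charges in $\WW$. We prove that the Riesz potential $\I_{d-\beta}$ maps $\WW\cap L_1$ to $L_1(\nu)$ for every $\beta$-Frostman measure $\nu$, provided $0<\beta<\kappa$. This range is exact for smooth Fourier constraints and, after localization, for every $\WW$. The underlying estimate contains Stolyarov's Hardy--Littlewood--Sobolev inequality for $p=1$. For differential constraints we show that $\kappa$ is the least dimension of a flat solution, as conjectured by Arroyo-Rabasa, De Philippis, Hirsch, and Rindler and by Rai\c{t}\u{a}. For smooth Fourier constraints, $\kappa$ need not be an integer. We also prove an endpoint maximal inequality and an atomic decomposition for every $\WW$ without delta measures.
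\end{abstract}

\section{Invariant spaces and their dimension}\label{S1}
Fix natural numbers $d$ and $\ell$. An \emph{invariant space} is a closed linear subspace $\WW$ of $\Sw'(\R^d,\R^\ell)$ preserved by translations and dilations. Measures are non-negative, whereas charges may be signed or vector-valued. The variation of a charge $f$ is $|f|$, and $\|f\|=|f|(\R^d)$. A charge is tempered if its variation has polynomial growth. Balls $B_r(x)$ are open, and $B_r=B_r(0)$. The spectrum of a distribution is the support of its Fourier transform $\hat f(\xi)=\int f(x)e^{-2\pi i\scp{x}{\xi}}dx$.

\begin{Ex}\label{ExOmega}
Let $\Omega$ be a smooth mapping from $S^{d-1}$ to a complex Grassmannian of $\Co^l=\R^{2l}$, extended to be constant on rays. The distributions $f$ such that $\pi_{\Omega(\xi)^\perp}\hat f=0$ outside the origin form an invariant space $\W^\Omega$. Here $\pi$ denotes the orthogonal projection.
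\end{Ex}
\begin{Ex}\label{ExPDE}
The kernel of a homogeneous linear differential operator $\A$ with constant real matrix coefficients is an invariant space. We write $\mathbb A(\xi)$ for the symbol of $\A$.
\end{Ex}

Let $\I_\alpha$ be the Riesz potential, that is, the Fourier multiplier with the symbol $|\xi|^{-\alpha}$, $0<\alpha<d$. Stolyarov \cite{HLS} proved that the Besov--Lorentz inequality
\eq{\label{Old}
\|\I_\alpha f\|_{\dot B^{0,1}_{d/(d-\alpha),1}}\lesssim\|f\|_{L_1},\qquad f\in\WW\cap L_1,
}
holds exactly when $\WW$ contains no charge $a\otimes\delta_0$ with $a\ne0$. We replace this dichotomy with a scale of $L_1\to L_1$ inequalities governed by one number.

\begin{Def}
For a non-zero charge $f$, set $\dim f=\inf\{\dim_{\mathrm H}E\mid |f|(E)>0\}$. The dimension $\kappa=\kappa(\WW)$ is the infimum of $\dim f$ over all non-zero tempered charges $f\in\WW$. If there are none, $\kappa=d$.
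\end{Def}

Let $\Fr_\beta$ be the set of measures $\nu$ such that $\nu(B_r(x))\le r^\beta$ for all $x$ and $r$. From now on, $\alpha=d-\beta$. Let $P_t(x)=c_dt(t^2+|x|^2)^{-\frac{d+1}2}$ be the Poisson kernel. We use the notation
\eq{
f_t=P_t*f,\qquad [f]=\int P_1\,d|f|,\qquad S_\theta(f,t)=\sup_{\nu\in\Fr_\beta}\int_{\R^d}|f_t(x)|\big(t^\alpha\nu_t(x)\big)^\theta dx.
}
The constants hidden in $\lesssim$ never depend on $f$ or $\nu$.

\begin{Th}\label{Main}
Let $\WW$ be an invariant space and let $0<\beta<d$.
\begin{enumerate}[1\textup)]
\item If $\beta<\kappa$, then for any $\theta\in(0,1]$ and any finite charge $f\in\WW$,
\eq{\label{Besov}
\int_0^\infty S_\theta(f,t)\,\frac{dt}t\lesssim\|f\|.
}
In particular,
\eq{\label{Trace}
\int_{\R^d}|\I_{d-\beta}f|\,d\nu\lesssim\|f\|_{L_1},\qquad f\in\WW\cap L_1\cap L_\infty,\quad\nu\in\Fr_\beta.
}
Here $\I_{d-\beta}$ may be replaced with any multiplier whose symbol is homogeneous of order $\beta-d$ and smooth outside the origin.
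\item If $\WW=\W^\Omega$, then \eqref{Trace} holds if and only if $\beta<\kappa$.
\item Fix a non-negative $\zeta\in C_c^\infty(\R^d)$ equal to one on $[-1,1]^d$. For arbitrary $\WW$, the inequality
\eq{\label{Local}
\int_{[-1,1]^d}|\I_{d-\beta}(\zeta f)|\,d\nu\lesssim[f],\qquad f\in\WW\cap C^\infty,\quad\nu\in\Fr_\beta,
}
holds if and only if $\beta<\kappa$.
\end{enumerate}
\end{Th}
The boundedness of $f$ in \eqref{Trace} only serves to make the potential continuous. Some localization is needed in the third item because $\WW\cap L_1$ may be trivial, as for $\WW=\ker\partial_1$.

We turn to the computation of $\kappa$. Let $\WW^\perp\subset\Sw(\R^d,\R^\ell)$ be the annihilator of $\WW$. For a unit vector $a\in\R^\ell$, consider the closed symmetric cone
\eq{
\Sigma_a=\{0\}\cup\{\xi\in\R^d\mid\hat\varphi(\xi)\cdot a=0\text{ for all }\varphi\in\WW^\perp\},
}
where the dot is the bilinear product. Thus, a non-zero $\xi$ lies in $\Sigma_a$ exactly when $a\otimes\cos2\pi\scp{\xi}{\cdot}\in\WW$. This means $a\in\Omega(\xi)\cap\Omega(-\xi)$ in Example \ref{ExOmega}, and $\mathbb A(\xi)a=0$ in Example \ref{ExPDE}. With $L$ running over linear subspaces of $\R^d$, set
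\eq{
k_-=\min_a\max\{\dim L\mid L\cap\Sigma_a=\{0\}\},\qquad k_+=\min_a\min\{d-\dim L\mid L\subset\Sigma_a\}.
}
If $a\otimes\mu\in\WW$, then the spectrum of $\mu$ lies in $\Sigma_a$, by translation invariance. Conversely, if $\{0\}\ne L\subset\Sigma_a$, then the flat charge $a\otimes\HH^{d-\dim L}|_{L^\perp}$ belongs to $\WW$, since $\int_{L^\perp}\varphi=\int_L\hat\varphi$. In particular, $\WW$ contains no delta measures if and only if $k_-\ge1$.

\begin{Th}\label{Dimension}
We always have $k_-\le\kappa\le k_+$. If $\WW=\ker\A$, or $\WW=\W^\Omega$ with real analytic $\Omega$, then $\kappa=k_+$. On the other hand, there is a smooth $\Omega$ on $S^2$ such that $1<\kappa(\W^\Omega)<2$.
\end{Th}

\begin{Rem}
Under the hypothesis of \eqref{Old} we have $\kappa\ge1$, so \eqref{Besov} and \eqref{Trace} hold for all $\beta<1$. Moreover, \eqref{Besov} with any single $\beta$ implies \eqref{Old} for all orders of the potential. Indeed, let $1<p<\infty$ and $\theta=1-1/p$. If $g\ge0$ and $\int g$ is a small constant, then $g*P_1\in\Fr_\beta$, and $(g*P_2)^\theta\ge g^\theta*P_2$ by Jensen's inequality. By duality and scaling, $t^{d\theta}\|f_{3t}\|_{L_p}\lesssim S_\theta(f,t)$. Interpolation between two values of $p$ turns $L_p$ into $L_{p,1}$.
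\end{Rem}

\begin{Cor}
Let $\A$ be a homogeneous operator of constant rank and let $0<\beta<d$. Then \eqref{Trace} holds for the solutions of $\A f=0$ if and only if $\beta<k_+$.
\end{Cor}
This is the case $\Omega=\ker\mathbb A$ of the two theorems. The dimension bound is also valid locally and with lower order terms.
\begin{Cor}\label{ADHRCor}
Let $\A$ be a linear differential operator with constant coefficients, and let $k_+$ be computed from its principal part. If a non-zero charge $f$ solves $\A f=0$ in an open set, then $\dim f\ge k_+$.
\end{Cor}
For example, the solutions of $(\partial_1^3+\partial_2^3+\partial_3^3)f=0$ in $\R^3$ have dimension at least $2$, while $k_-=1$.

Although the Riesz potential estimate fails at $\beta=\kappa$, a maximal function estimate may survive. For a ball $B$ of radius $r_B$, let $N_f(B)$ be the supremum of $\scp f\varphi$ over all $r_B^{-1}$-Lipschitz functions $\varphi$ that vanish outside $B$. Set
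\eq{
\M_\beta f(x)=\sup_{B\ni x}r_B^{-\beta}N_f(B).
}
Following Spector and Stolyarov \cite{SS}, call a scalar charge $b$ a $\beta$-atom if it is supported in a cube $Q$ of side $l(Q)$, has zero mean, and satisfies $\|b\|\le1$ and $|e^{t\Delta}b|\le t^{(\beta-d)/2}l(Q)^{-\beta}$ for all $t>0$. The unit ball of their space $DS_\beta$ is the weak-$*$ closed convex hull of the $\beta$-atoms.

\begin{Th}\label{Endpoint}
Let $0<\beta<\kappa$, or let $\beta=k$ be an integer with $1\le k\le k_-$. Then every finite charge $f=(f^1,\dots,f^\ell)\in\WW$ satisfies
\eq{\label{Maximal}
\sup_{\nu\in\Fr_\beta}\int\M_\beta f\,d\nu\lesssim\|f\|
}
and $\|f^i\|_{DS_\beta}\lesssim\|f\|$. In particular, both estimates hold with $\beta=1$ whenever $\WW$ has no delta measures.
\end{Th}
Thus, symmetric gradients lie in $DS_{d-1}$. The case $k=d$ recovers Uchiyama's theorem \cite{Uch} on the embedding into the real Hardy class. One endpoint question remains. When $k_-<\kappa$, we do not know whether Theorem \ref{Endpoint} holds with $\beta=\kappa$, or whether the charges in $\WW$ are absolutely continuous with respect to $\HH^\kappa$.

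\medskip
Let us compare these results with earlier work. Inequality \eqref{Old} has recently been extended to anisotropic dilations \cite{Aniso}; we work with isotropic ones only. Trace inequalities with the target $L_q(\nu)$, $q>1$, are in \cite{GRvS} and \cite{HLS}. The case $q=1$ goes back to Maz'ya and to Meyers and Ziemer for gradients (see \cite{Maz}) and to Adams \cite{Adams} for the Hardy class. Rai\c{t}\u{a}, Spector, and Stolyarov \cite{RSS} settled it for solenoidal charges. General constraints are described as an open area in \cite{SS}. Atomic decompositions were known for solenoidal charges \cite{HS} and for gradients \cite{SSS}. In the martingale model, the analogs of \eqref{Trace} and of the dimension estimate are due to Ayoush, Stolyarov, and Wojciechowski \cite{ASW}; see \cite{Mart} for endpoint results in that model.

The dimension problem was raised by Roginskaya and Wojciechowski \cite{RW}, who obtained the bound $\kappa\ge1$. The bound $\kappa\ge k_-$ was proved by Arroyo-Rabasa, De Philippis, Hirsch, and Rindler \cite{ADHR} for differential constraints and by Stolyarov \cite{Dim} for $\W^\Omega$. Ayoush \cite{Ay} improved it for certain symbols; see also \cite{AR} for complex-elliptic operators. Corollary \ref{ADHRCor} is the dimension bound conjectured in \cite{ADHR}, where the conjecture is also credited to Rai\c{t}\u{a}. That paper restates it as $|f|\ll\HH^{k_+}$, and we do not prove this stronger form. The same dimension bound was conjectured for smooth $\Omega$ in \cite{AW}, and the integrality of $\kappa$ was asked in \cite{SS}. Theorem \ref{Dimension} answers both questions positively for analytic constraints and negatively for smooth ones.

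Section \ref{S2} turns the dimension bound for non-negative measures into a uniform estimate, in the spirit of the local entropy averages of \cite{HoSh}. Section \ref{S3} proves \eqref{Besov}. It uses the telescoping sum and the flat/convex alternative of \cite{ASW,HLS}, and $S_\theta$ is a Euclidean relative of the Bellman function in \cite{Mart}. The heavy tails of the Poisson kernel allow us to dispense with the graphs of \cite{HLS}. As a by-product, the dimension problem reduces to non-negative measures; a reduction of this kind is attributed to Nazarov in \cite{Dim}. Section \ref{S4} proves necessity. Sections \ref{S5} and \ref{S6} prove Theorem \ref{Dimension}, and Sections \ref{S7} and \ref{S8} prove Theorem \ref{Endpoint}.

\section{Uniform estimates for non-negative measures}\label{S2}
We will freely use the semigroup property of $P_t$ and Harnack's inequality: $P_s(x)\asymp P_t(y)$ when $s\asymp t$ and $|x-y|\lesssim t$. Summation over dyadic annuli gives
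\eq{\label{Frost}
t^\alpha\nu_t\lesssim1,\qquad\nu\in\Fr_\beta.
}

\begin{Le}\label{Compact}
A sequence of measures with $[\mu^n]\le1$ has a subsequence converging, against $C_c$ and in $\Sw'$, to a measure $\mu$ with $[\mu]\le1$. Along it, for $0<r<1$ and $1\le p\le2$,
\[
\limsup_n\|\mu^n_r\|_{L_p(B_1)}\le\|\mu_r\|_{L_p(B_1)}+C_dr.
\]
\end{Le}
\begin{proof}
The first claim holds because the measures have uniform polynomial growth. For the second, split $\mu^n$ with a continuous compactly supported cutoff equal to one on $B_2$. The Poisson extensions of the near parts converge uniformly on $B_1$. The far parts contribute $O(r)$, since $P_r(x-y)\lesssim rP_1(y)$ for $|x|\le1$ and $|y|\ge2$.
\end{proof}

Let $\K$ be the set of measures $\mu$ such that $[\mu]\le1$ and $a\otimes\mu\in\WW$ for some unit vector $a$. This set is compact. Let $\kappa^*$ be the largest $\gamma\in[0,d]$ such that every $\mu\in\K$ satisfies
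\[
\limsup_{r\to0}\frac{\log\mu(B_r(x))}{\log r}\ge\gamma\qquad\text{for $\mu$-almost all }x.
\]
Since $\dim\mu$ is the essential infimum of the corresponding lower limits, $\kappa\le\kappa^*$. We will see that $\kappa=\kappa^*$.

\begin{St}\label{Uniform}
If $0<\gamma<\kappa^*$, then
\[
\eps_J:=\sup_{\mu\in\K}\mu\{x\in B_2\mid\mu(B_{2^{-J}}(x))>2^{-\gamma J}\}\longrightarrow0,\qquad J\to\infty.
\]
\end{St}
\begin{proof}
Fix $\gamma'\in(\gamma,\kappa^*)$. Call a point $x$ $(j,n)$-dense if
\[
\mu\big(\overline{B_{2^{-j-i}}(x)}\big)\ge2^{-\gamma'i}\mu(B_{2^{-j}}(x)),\qquad i=1,\dots,n.
\]
Let $U_n(\mu)$ be the set of $(0,n)$-dense points of $\overline{B_1}$. The ball on the left is closed and the one on the right is open, so the condition is closed in the pair $(\mu,x)$. Hence $U_n(\mu)$ is compact, and if $\mu^s\to\mu$, the sets $U_n(\mu^s)$ eventually lie in any given neighborhood of $U_n(\mu)$. It follows that the functions $\mu\mapsto\mu(U_n(\mu))$ are upper semicontinuous on $\K$. They decrease to zero as $n\to\infty$, because $\gamma'<\kappa^*$. By Dini's theorem, $\delta_n:=\sup_\K\mu(U_n(\mu))\to0$.

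Let $\mu\in\K$ and $j\ge0$. By invariance, the $(j,n)$-dense points of $B_{2^{-j}}(y)$ have measure at most $\delta_n2^{-jd}\mu_{2^{-j}}(y)$. Integrating over $y\in B_3$, we see that the $(j,n)$-dense points of $B_2$ have measure $O(\delta_n)$. Fix $\sigma>0$ with $\gamma'(1-\sigma)>\gamma$. Outside a set of measure $O(\delta_n/\sigma)$, a point $x\in B_2$ is $(j,n)$-dense for at most $\sigma J$ indices $j\in[0,J)$.

For such $x$, start at $j=0$ and proceed as long as $j\le J-n$. If $x$ is $(j,n)$-dense, pass to $j+1$. Otherwise, pass to some $j+i$, $1\le i\le n$, at which the measure of the ball drops at least by the factor $2^{-\gamma'i}$. We obtain
\[
\mu(B_{2^{-J}}(x))\lesssim2^{-\gamma'(J-n-\sigma J)}=o(2^{-\gamma J}).
\]
Thus, $\limsup\eps_J\lesssim\delta_n/\sigma$ for every $n$.
\end{proof}

\begin{Cor}\label{LpGrowth}
Let $0<\beta<\kappa^*$ and $\delta>0$. There exist arbitrarily small $r,\theta>0$ such that
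\[
r^{\alpha\theta}\|\mu_r\|_{L_p(B_1)}\le\delta,\qquad\mu\in\K,\quad p=\frac1{1-\theta}.
\]
\end{Cor}
\begin{proof}
Take $\gamma\in(\beta,\kappa^*)$ and $r=2^{-J}$. Split $\mu$ into three parts. The part outside $B_2$ contributes $O(r)$ to $\mu_r$ on $B_1$. The part on the exceptional set of Proposition \ref{Uniform} has an extension with $L_p$ norm $O(\eps_Jr^{-d\theta})$. The remaining part gives mass at most $r^\gamma$ to any ball of radius $r/2$. Its extension is therefore $O(r^{\gamma-d})$ in $L_\infty$ and $O(1)$ in $L_1$. Consequently, with a dimensional constant,
\[
r^{\alpha\theta}\|\mu_r\|_{L_p(B_1)}\lesssim r+\eps_Jr^{-\beta\theta}+r^{(\gamma-\beta)\theta}.
\]
Define $\theta$ by letting $r^\theta$ be a small fixed number, and send $J$ to infinity.
\end{proof}

\section{Flat/convex alternative and the trace inequality}\label{S3}
Fix a countable family $\{\varphi^i\}\subset\Sw(\R^d,\R^\ell)$ whose annihilator is $\WW$, and write $\varphi_{x,t}(y)=t^{-d}\varphi((y-x)/t)$. The deviation of a finite charge $f$ from $\WW$ at the scale $t$ is measured by
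\[
e_N(f,t)=\sum_{i\le N}\int_{\R^d}|\scp f{\varphi^i_{x,t}}|\,dx.
\]

\begin{Le}\label{Step}
Let $0<\beta<\kappa^*$ and $\delta>0$. There exist arbitrarily small $r,\theta>0$ and a number $N$ such that, with $p=1/(1-\theta)$, every $\R^\ell$-valued function $g$ with $[g]<\infty$ satisfies
\[
r^{\alpha\theta}\|g_r\|_{L_p(B_1)}\le\delta|g_1(0)|+N\Big([g]-|g_1(0)|+\sum_{i\le N}|\scp g{\varphi^i}|\Big).
\]
\end{Le}
\begin{proof}
Take $r$ and $\theta$ from Corollary \ref{LpGrowth} with $\delta/3$ in place of $\delta$ and with $C_dr<\delta/3$. Suppose that for each $N$ some $g^N$ with $[g^N]=1$ violates the inequality. The left hand sides are bounded, so the expressions in parentheses tend to zero. Along a subsequence, $g_1^N(0)$ tends to a unit vector $a$, and $|g^N|$ tends to a measure $\mu$. By the Cauchy--Schwarz inequality,
\[
\big[g^N-a|g^N|\big]^2\le2\big(1-\scp{g_1^N(0)}a\big)\to0.
\]
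So $g^N\to a\otimes\mu$ in $\Sw'$. The limit annihilates all the $\varphi^i$, whence $\mu\in\K$. By Lemma \ref{Compact}, the upper limit of the left hand sides is at most $2\delta/3$. However, they exceed $\delta|g_1^N(0)|$, which tends to $\delta$.
\end{proof}

\begin{St}\label{Robust}
Let $0<\beta<\kappa^*$ and $0<\theta\le1$. There exists $N$ such that for any finite charge $f$, not necessarily in $\WW$, and uniformly in $T>0$,
\[
\int_0^TS_\theta(f,t)\,\frac{dt}t\lesssim\|f\|+\int_0^Te_N(f,t)\,\frac{dt}t.
\]
\end{St}
\begin{proof}
By \eqref{Frost}, we may decrease $\theta$. Take $r,\theta,N$ from Lemma \ref{Step}, where $\delta$ will be chosen depending on $d$ only. Fix $x$, $t$, and $\nu\in\Fr_\beta$. Put $s=(1+r)t$ and $g(y)=f_{rt}(x+ty)$. Then
\[
g_r(y)=f_{2rt}(x+ty),\qquad g_1(0)=f_s(x),\qquad[g]=P_t*|f_{rt}|(x).
\]
We also have $\int_{B_1}\nu_{2rt}(x+ty)\,dy\lesssim\nu_{t+2rt}(x)\lesssim\nu_s(x)$ with dimensional constants. By H\"older's inequality,
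\[
\int_{B_1}\Big(|f_{2rt}|\big((2rt)^\alpha\nu_{2rt}\big)^\theta\Big)(x+ty)\,dy\le C(d)\,r^{\alpha\theta}\|g_r\|_{L_p(B_1)}\big(s^\alpha\nu_s(x)\big)^\theta.
\]
Apply Lemma \ref{Step}, use \eqref{Frost} in the terms carrying the factor $N$, and integrate in $x$. Note that $e_N(f_{rt},t)\le e_N(f,t)$. For small $\delta$, after taking the supremum over $\nu$, we arrive at
\eq{\label{Recursion}
S_\theta(f,2rt)\le\tfrac12S_\theta(f,(1+r)t)+C\Big(\|f_{rt}\|_{L_1}-\|f_{(1+r)t}\|_{L_1}+e_N(f,t)\Big).
}
Integrate \eqref{Recursion} over $(t_0,T)$ against $dt/t$. The function $t\mapsto\|f_t\|_{L_1}$ is non-increasing, so the difference of norms contributes at most $C\log(1+1/r)\|f\|$. Since $S_\theta\lesssim\|f\|$, changing the limits of integration by fixed factors costs $O(\|f\|)$. We may therefore absorb the term with $\frac12$ and let $t_0\to0$.
\end{proof}

\begin{St}\label{AbsCont}
If a finite charge $f$ satisfies $\int_0^1S_1(f,t)\,dt/t<\infty$, then $|f|\ll\HH^\beta$.
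\end{St}
\begin{proof}
Set $b_j=\sup_{\nu\in\Fr_\beta}2^{-j\alpha}\int|f_{2^{-j}}|\,d\nu$. For $t\in[2^{-j-2},2^{-j-1}]$ we have $|f_{2^{-j}}|\lesssim P_t*|f_t|$, so $b_j\lesssim S_1(f,t)$. Hence $\sum_{j\ge0}b_j<\infty$.

Let $\lambda=|f|$ and $X_j(x)=2^{j\beta}\lambda(B_{2^{-j}}(x))$, $j\in\Z$. Call $j$ a record for $x$ if $X_j(x)>0$ and $X_j(x)\ge X_i(x)$ for all $i\le j$. Let $E_j$ be the set of $x$ such that $j$ is a record and $|f_{2^{-j}}|\ge c2^{j\alpha}X_j(x)$ on $B_{2^{-j}}(x)$. Here $c$ is a small dimensional constant.

Suppose $\sup_jX_j(x)=\infty$ and $x$ is a $\lambda$-Lebesgue point of $df/d\lambda$, with the unit vector $a$ as its value. Then $|f-a\otimes\lambda|(B_{2^{-i}}(x))=o_i2^{-i\beta}X_i(x)$, where $o_i\le2$ and $o_i\to0$ as $i\to\infty$. Along the infinite sequence of records $j\to\infty$, we have on $B_{2^{-j}}(x)$
\[
|f_{2^{-j}}-a\lambda_{2^{-j}}|\lesssim\sum_{i\le j}2^{i-j}2^{i\alpha}o_iX_i(x)=o\big(2^{j\alpha}X_j(x)\big),\qquad\lambda_{2^{-j}}\ge2c\,2^{j\alpha}X_j(x).
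\]
Thus, $x$ belongs to infinitely many $E_j$.

The measure $X_j^{-1}\lambda|_{E_j}$ gives mass at most $2^{(1-i)\beta}$ to any ball $B$ of radius $2^{-i}$ with $i\le j$, because $X_j\ge X_{i-1}\ge2^{(i-1)\beta}\lambda(B)$ on $B\cap E_j$. Its convolution with the uniform probability measure on $B_{2^{-j}}$ is therefore a bounded multiple of an element of $\Fr_\beta$. Testing $b_j$ against it gives $\lambda(E_j)\lesssim b_j$. By the Borel--Cantelli lemma, $\sup_jX_j<\infty$ almost everywhere with respect to $\lambda$. This implies $\lambda\ll\HH^\beta$.
\end{proof}

Let $f\in\WW$ be a tempered charge, let $\zeta\in C_c^\infty$, and let $\varphi\in\WW^\perp$. Then $\scp{\zeta f}{\varphi_{x,t}}=\scp f{(\zeta-\zeta(x))\varphi_{x,t}}$. Integrating in $x$, we get, for any $M$,
\eq{\label{Commutator}
\int_{\R^d}|\scp{\zeta f}{\varphi_{x,t}}|\,dx\lesssim t\int(1+|y|)^{-M}d|f|(y),\qquad t\le1.
}
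Propositions \ref{Robust} and \ref{AbsCont} applied to $\zeta f$ show that $\dim f\ge\kappa^*$ if $f\ne0$. Hence
\eq{\label{Equal}
\kappa=\kappa^*.
}

\begin{proof}[Proof of sufficiency in Theorem \ref{Main}]
Inequality \eqref{Besov} follows from \eqref{Equal} and Proposition \ref{Robust}, since $e_N(f,t)=0$ for $f\in\WW$. Let $T$ be a multiplier with a smooth symbol $\sigma$ homogeneous of order $-\alpha$. Choose $\chi\in C_c^\infty(0,\infty)$ with $\int\chi(t)\,dt/t=1$, and define $\Phi\in\Sw$ by $\hat\Phi(\xi)=\sigma(\xi)\chi(|\xi|)e^{2\pi|\xi|}$. Then
\[
Tf=\int_0^\infty t^\alpha\,\Phi_{0,t}*f_t\,\frac{dt}t,\qquad\int t^\alpha|\Phi_{0,t}*f_t|\,d\nu\lesssim S_1(f,t),
\]
because $|\Phi_{0,t}|\lesssim P_t$. This proves \eqref{Trace}. For \eqref{Local}, apply the same formula to $\zeta f$. The range $t\le1$ is controlled by Proposition \ref{Robust} and \eqref{Commutator}. The range $t\ge1$ gives a function bounded by $C\|\zeta f\|$.
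\end{proof}

\section{Self-improvement and necessity}\label{S4}
\begin{St}\label{Necessity}
If \eqref{Local} holds, then $\kappa>\beta$.
\end{St}
\begin{proof}
Let $\mu\in\K$. The kernel of $\I_\alpha$ is a positive multiple of $|x|^{-\beta}$. By mollification, Fatou's lemma, and scaling, \eqref{Local} gives
\eq{\label{OnCube}
\int_Q\int_Q\frac{d\mu(y)\,d\nu(x)}{|x-y|^\beta}\lesssim\int_Q\mu_{l(Q)}(x)\,dx
}
for all axis-parallel cubes $Q$ and all $\nu\in\Fr_\beta$. Shift the dyadic grid so that the boundaries of its cubes are $\mu$-null. Let $Q_j(x)$ be the dyadic cube of side $2^{-j}$ containing $x$, and now put $X_j(x)=2^{j\beta}\mu(Q_j(x))$. If $Q$ is dyadic and $l(Q)=2^{-j}$, then $\sum_{s\ge j}X_s(x)\lesssim\int_Q|x-y|^{-\beta}d\mu(y)$ on $Q$.

\paragraph{A test measure.} Fix such a cube $Q$ with $\mu(Q)>0$, fix a number $n$, and let $J=j+n$. On $Q$, define
\[
Y_i=\max_{j\le s\le i}X_s,\qquad w_i=\frac1{Y_{i-1}}-\frac1{Y_i}\quad(j<i<J),\qquad w_J=\frac1{Y_{J-1}}.
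\]
Let $\nu$ be the measure on $Q$ with the density $\sum_{j<i\le J}w_i2^{i\alpha}X_i$. Note that $2^{i\alpha}X_i\,dx$ and $\mu$ agree on the dyadic cubes of side $2^{-i}$, and $w_i$ is constant on these cubes.

Consider a dyadic cube $R\subset Q$ of side $2^{-s}$. The terms with $i>s$, if any, contribute $\mu(R)/Y_s\le2^{-s\beta}$ to $\nu(R)$. The terms with $i\le s$ contribute $O(2^{s\alpha}|R|)=O(2^{-s\beta})$, since $w_iX_i\le2^\beta$. So $\nu$ is a bounded multiple of an element of $\Fr_\beta$, uniformly in $n$.

We have $X_i(Y_{i-1}^{-1}-Y_i^{-1})=Y_i/Y_{i-1}-1\ge\log(Y_i/Y_{i-1})$. With $Z=\sum_{j<s\le J}X_s$, it follows that
\[
\int_QZ\,d\nu\ge\int_Q\Big(\log\frac{Y_J}{X_j}+\frac Z{Y_J}\Big)d\mu\ge\int_Q\log\frac Z{X_j}\,d\mu.
\]
By \eqref{OnCube} and the inequality between the arithmetic and geometric means,
\eq{\label{Drift}
\frac1n\sum_{s=j+1}^{j+n}\int_Q\log\frac{X_s}{X_j}\,d\mu\le C\int_Q\mu_{2^{-j}}\,dx-\mu(Q)\log n,
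}
where $C$ is independent of $n$, $Q$, and $\mu$.

\paragraph{Gain of dimension.} Fix $n$ with $\log n\ge2C+1$. Let $R$ be any dyadic cube with $\mu(R)>0$, and put $h_j=\int_R\log X_j\,d\mu$. For large $j$ we have $\int_R\mu_{2^{-j}}\le2\mu(R)$. Summing \eqref{Drift} over $Q\subset R$, we find $s\in(j,j+n]$ with $h_s\le h_j-\mu(R)$. Thus, $\liminf h_j/j\le-\mu(R)/n$.

Since $\mu\{x\in R\mid X_j<2^{-j\alpha}e^{-u}\}\le|R|e^{-u}$, replacing $X_j$ with $\max(X_j,2^{-j\alpha})$ changes $h_j$ by $O(1)$. After this replacement, Fatou's lemma applies to the functions $j^{-1}\log X_j$. As $R$ is arbitrary, we obtain $\liminf j^{-1}\log X_j\le-1/n$ almost everywhere with respect to $\mu$.

Finally, $\mu(3Q_j(x))\le j^2\mu(Q_j(x))$ for almost all $x$ and all large $j$, by the Borel--Cantelli lemma. So cubes may be replaced with balls, and $\kappa^*\ge\min(d,\beta+1/n)>\beta$. It remains to use \eqref{Equal}.
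\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Main}]
We need to show that \eqref{Trace} implies \eqref{Local} for $\W^\Omega$. Let $f\in\W^\Omega$ be a charge with $[f]<\infty$. Take $\chi\in C_c^\infty(\R^d)$ equal to one near the origin, and write
\eq{\label{Localization}
\zeta f=F+\sum_{j\ge-1}h^j,\qquad\hat F=(1-\chi)\pi_\Omega\widehat{\zeta f},
}
where $\hat h^{-1}=\chi\widehat{\zeta f}$ and $\hat h^j(\xi)=(\chi(2^{-j-1}\xi)-\chi(2^{-j}\xi))\pi_{\Omega(\xi)^\perp}\widehat{\zeta f}(\xi)$ for $j\ge0$. The multipliers with $j\ge0$ are dilates of one Schwartz multiplier that annihilates $\W^\Omega$. By \eqref{Commutator}, $\|h^j\|_{L_1}\lesssim2^{-j}[f]$. Hence $F\in\W^\Omega$ and $\|F\|\lesssim[f]$.

If $f$ is smooth, then $F\in\Sw$, and \eqref{Trace} applies to $F$. Further, $\|\I_\alpha h^{-1}\|_{L_\infty}\lesssim[f]$, and $|\I_\alpha h^j|\lesssim2^{-j\alpha}P_{2^{-j}}*|h^j|$ for $j\ge0$. By \eqref{Frost}, $\int|\I_\alpha h^j|\,d\nu\lesssim\|h^j\|_{L_1}$ for $j\ge0$. Summation gives \eqref{Local}.
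\end{proof}

\section{Measures with spectrum in an analytic cone}\label{S5}
A symmetric cone $\Sigma\ni0$ is called \emph{analytic} if $\Sigma\cap S^{d-1}$ is the zero set of a real analytic function on $S^{d-1}$. The cones $\Sigma_a$ are analytic for $\ker\A$, and for $\W^\Omega$ with analytic $\Omega$. The intersection of an analytic cone with a subspace is analytic.

\begin{Th}\label{L2}
Let an analytic cone $\Sigma$ contain no subspace of dimension greater than $m$, and let $\eps>0$. Then every measure $\mu$ with spectrum in $\Sigma$ satisfies
\[
\|\mu_r\|_{L_2(B_1)}\lesssim r^{-\frac m2-\eps}[\mu],\qquad0<r<1.
\]
\end{Th}
We test $\mu$ against a function whose spectrum is near an almost flat piece of $\Sigma$. At every scale, the size of this function varies slowly in the direction normal to the piece. We may therefore average $\mu$ in that direction, which brings its spectrum close to a hyperplane section of $\Sigma$. Fixing the direction once for all scales is the device of Guth \cite{Guth}. Multiscale bounds through projections also appear in work on distance sets, e.g.\ \cite{KS}.

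We need a theorem of Kurdyka and Parusi\'nski \cite{KP}. \emph{There is $M=M(d)$ such that any subset of $\R^d$ definable in an o-minimal structure is a finite union of sets $\Gamma$, in each of which any two points $\xi,\xi'$ are joined by an arc of length at most $M|\xi-\xi'|$.}

\begin{Le}\label{FlatPieces}
Let $\Sigma$ be an analytic cone different from its linear span $H$, and let $\eta>0$. Then $\Sigma$ is a finite union of sets $\Gamma$, for each of which there is a unit vector $v\in H$ with
\eq{\label{Flat}
|\scp{\xi-\xi'}v|\le\eta|\xi-\xi'|,\qquad\xi,\xi'\in\Gamma.
}
\end{Le}
\begin{proof}
We have $\dim H\ge2$ by symmetry, so $\Sigma$ has empty interior in $H$ by analyticity. The cone $\Sigma$ is definable in the o-minimal structure $\R_{\mathrm{an}}$. By cell decomposition, it is a finite union of definable $C^1$ submanifolds $Z$ of positive codimension in $H$. Let $v$ run over a finite $(\eta/M)$-net of the unit sphere of $H$. Let $Z_v$ be the set of points at which $Z$ has a unit normal in $H$ within $\eta/M$ of $v$. These sets are definable and cover $\Sigma$. Apply the quoted theorem to each $Z_v$ and integrate along the arcs.
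\end{proof}

Fix $\psi=P_1*\varphi^2$, where $\varphi\ne0$ is a real even Schwartz function with spectrum in $B_{1/2}$. Then $\psi\asymp P_1$, and the spectrum of $\psi$ lies in $B_1$. If $[\mu]\le1$ and $\mu$ has spectrum in $\Sigma$, then $\widehat{\psi\mu}$ is bounded and vanishes outside $\Sigma+B_1$.

\begin{proof}[Proof of Theorem \ref{L2}]
Let $[\mu]=1$. Since $\mu_r\lesssim(\psi\mu)_r+1$ on $B_1$, it suffices to prove
\eq{\label{FourierL2}
\|\widehat{\psi\mu}\|_{L_2(B_R)}\lesssim R^{\frac m2+\eps},\qquad R\ge1.
}
We use induction on the dimension of the span $H$ of $\Sigma$. If $\Sigma=H$, then \eqref{FourierL2} follows from $|(H+B_1)\cap B_R|\lesssim R^m$. Assume $\Sigma\ne H$.

\paragraph{Almost invariant measures.} Let $C_*$ be a large constant depending on $d$ only. We claim that for each unit $v\in H$ there exist $A\ge2$ and $L\ge1$ such that
\eq{\label{OneScale}
\|\sigma_{1/A}\|_{L_2(B_1)}\le C_*^{-1}A^{\frac m2+\eps}[\sigma]
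}
for every measure $\sigma$ with spectrum in $\Sigma$ and $|\partial_v\sigma|\le\frac{d+3}L\sigma$.

Indeed, apply the induction hypothesis to $\Sigma\cap v^\perp$ with $\eps/2$. It provides $A$ such that $\|\sigma_{1/A}\|_{L_2(B_1)}+C_d\le\frac12C_*^{-1}A^{m/2+\eps}$ whenever $[\sigma]\le1$ and $\sigma$ has spectrum in $\Sigma\cap v^\perp$. If no $L$ works for this $A$, take a limit $\sigma$ of normalized counterexamples as $L\to\infty$. Then $\partial_v\sigma=0$, so $\sigma$ has spectrum in $\Sigma\cap v^\perp$. This contradicts Lemma \ref{Compact}.

Put $\eta(v)=1/(AL)$. Cover the unit sphere of $H$ by finitely many balls $B_{\eta(v)/2}(v)$, and apply Lemma \ref{FlatPieces} with the smallest of their radii. Each piece $\Gamma$ then satisfies \eqref{Flat} with one of the centers $v$ and with $\eta=\eta(v)$. Fix $\Gamma$ and the corresponding $v,A,L,\eta$. None of these depend on $R$ or $\mu$. By duality, it suffices to prove
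\eq{\label{Dual}
\int|g|\,d\mu\lesssim R^{\frac m2+\eps},\qquad g=\psi h,
}
where $\|h\|_{L_2}=1$ and $\hat h$ vanishes outside $(\Gamma+B_1)\cap B_R$.

\paragraph{Local sizes of $g$.} Define
\[
G^\rho(x)=\Big(\rho^{-d}\int|g(x-y)|^2\psi^2(y/\rho)\,dy\Big)^{\frac12},\qquad\mathcal E^\lambda\sigma=\int_\R\sigma(\,\cdot-\lambda tv)\,\phi(t)\,dt,
\]
where $\phi(t)=c(1+|t|)^{-d-3}$ is a probability density. For $\rho\le\eta$, we have
\eq{\label{LocConst}
G^\rho\lesssim\mathcal E^{\rho/\eta}G^\rho,\qquad G^\rho\lesssim P_\rho*G^\rho,\qquad(A\rho)^{-d}\int_{B_{A\rho}(x)}(G^\rho)^2\lesssim G^{A\rho}(x)^2,
}
with constants depending on $d$ only. The third inequality follows from $\psi\asymp P_1$.

For the other two, let $g^\omega(x)=\int g(x-y)\psi(y/\rho)e^{2\pi i\scp\omega y}dy$. By Plancherel's theorem, $\int|g^\omega(x)|^2d\omega=\rho^dG^\rho(x)^2$. The spectrum of $g^\omega$ lies in $B_{1/\rho}(\omega)$ and within distance $2$ of $\Gamma$. By \eqref{Flat}, its width in the direction $v$ is at most $4+\eta(4+2/\rho)\le10\eta/\rho$. So $g^\omega$ is reproduced by convolution along $v$ with a modulated Schwartz kernel of scale $\rho/\eta$. It is also reproduced by convolution in $\R^d$ with a modulated Schwartz kernel of scale $\rho$. Thus, $|g^\omega|\lesssim\mathcal E^{\rho/\eta}|g^\omega|$ and $|g^\omega|\lesssim P_\rho*|g^\omega|$. Minkowski's inequality in $L_2(d\omega)$ completes the proof of \eqref{LocConst}.

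\paragraph{Iteration.} Let $\sigma$ be a measure with spectrum in $\Sigma$ and $[\sigma]<\infty$, and let $\sigma'=\mathcal E^{\rho/\eta}\sigma$. Then $\sigma'$ has spectrum in $\Sigma$, and $|\partial_v\sigma'|\le\frac{d+3}{LA\rho}\sigma'$. Hence \eqref{OneScale} applies to $\sigma'$ after rescaling any ball of radius $A\rho$ to $B_1$. By \eqref{LocConst} and the Cauchy--Schwarz inequality on such balls,
\[
\int G^\rho d\sigma\lesssim\int G^\rho\sigma'_\rho\,dx\lesssim\int G^{A\rho}(x)\Big((A\rho)^{-d}\int_{B_{A\rho}(x)}(\sigma'_\rho)^2\Big)^{\frac12}dx
\]
with dimensional constants. We choose $C_*$ to absorb them and get
\eq{\label{Iteration}
\int G^\rho\,d\sigma\le A^{\frac m2+\eps}\int G^{A\rho}\,d\big(P_{A\rho}*\mathcal E^{\rho/\eta}\sigma\big).
}
The new measure again has spectrum in $\Sigma$.

Let $n\ge0$ be minimal with $A^n\ge R$. The spectrum of $g$ lies in $B_{2R}$, so $|g|\lesssim G^{\eta A^{-n}}$. Apply \eqref{Iteration} successively with $\rho=\eta A^{-n},\dots,\eta A^{-1},\eta$:
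\[
\int|g|\,d\mu\lesssim A^{(n+1)(\frac m2+\eps)}\int G^{1/L}\,d\tilde\mu,\qquad\tilde\mu=P_s*\mathcal E^1\mathcal E^{1/A}\cdots\mathcal E^{1/A^n}\mu,\quad s\le2.
\]
Translation by $y$ increases $[\,\cdot\,]$ at most $C(1+|y|)^{d+1}$ times. Since $\phi$ has a finite moment of order $d+1$ and $\sum A^{-i}\le2$, Minkowski's inequality gives $[\tilde\mu]\lesssim1$. Finally, $\psi(y)\psi(L(x-y))\lesssim P_1(x)$, so $G^{1/L}\lesssim L^{d/2}P_1$. This proves \eqref{Dual}.
\end{proof}

\begin{proof}[Proof of the first two assertions of Theorem \ref{Dimension}]
Flat charges show that $\kappa\le k_+$. By \eqref{Equal}, the lower bounds need to be checked only for $\mu\in\K$. Such a measure has spectrum in some $\Sigma_a$.

If a subspace $L$ meets $\Sigma_a$ only at the origin, then the restriction of $\widehat{\psi\mu}$ to $L$ has compact support. So the projection of $\psi\mu$ onto $L$ has bounded density, and $\mu(B_r(x))=O(r^{\dim L})$ as $r\to0$ for every $x$. Hence $\kappa\ge k_-$.

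If $\Sigma_a$ is analytic, Theorem \ref{L2} with $m=d-k_+$ gives, for small $r$,
\[
\int_{B_{1/2}}\mu(B_r(x))\,d\mu(x)\lesssim r^d\|\mu_r\|^2_{L_2(B_1)}\lesssim r^{k_+-2\eps}.
\]
By Chebyshev's inequality, the Borel--Cantelli lemma, and translation invariance, the local dimension of $\mu$ is at least $k_+$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ADHRCor}]
Let $\A_n$ be the principal part of $\A$, of order $n$, and let $\WW=\ker\A_n$. In Section \ref{S3}, take $\varphi^i=\A_n^*\phi^i$, where $\{\phi^i\}$ is dense in $\Sw$. Let $\zeta$ be a smooth cutoff compactly supported in the open set. By the Leibniz rule, $\A_n(\zeta f)$ is a sum of derivatives of order less than $n$ of finite charges. Since $\scp{\zeta f}{\varphi^i_{x,t}}=t^n\scp{\A_n(\zeta f)}{\phi^i_{x,t}}$, we have $e_N(\zeta f,t)=O(t)$ for $t\le1$. Propositions \ref{Robust} and \ref{AbsCont} give $|\zeta f|\ll\HH^\beta$ for all $0<\beta<\kappa=k_+$.
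\end{proof}

\section{A smooth constraint of fractional dimension}\label{S6}
We prove the last assertion of Theorem \ref{Dimension}. Let $d=3$ and let $N$ be large. Let $\Sigma$ be the cone generated by the closed balls of radius $\frac1{10N}$ centered at the points $n\in\Z^3$ with $0<|n|_\infty<N$. The ball centered at $n$ produces a spherical cap of angular radius at most $\frac\pi{20N|n|}$. The angle between non-parallel $n$ and $n'$ is at least $\frac1{|n||n'|}$, which exceeds the sum of the two radii. So $\Sigma\cap S^2$ is a finite union of disjoint small closed caps, and $\Sigma$ contains no plane.

Choose a smooth even real function $u$ on $S^2$ that vanishes exactly on $\Sigma$, and set
\[
\Omega(\xi)=\Co\cdot(1,u(\xi)\xi)\subset\Co^4,\qquad\xi\in S^2.
\]
Then $\Sigma_a\subset\Sigma$ for all $a$, with equality for $a=e_1$. Thus, $k_+=2$.

\paragraph{The bound $\kappa>1$.} By compactness, there is an even $\varphi\in\Sw(\R^3)$ such that $\hat\varphi\ge0$ is supported outside $\Sigma$ and has positive integral over every plane through the origin. Then $\int_0^\infty\varphi(t\omega)\,dt>0$ for all $\omega\in S^2$. Therefore, $\int_0^\infty t^\eps\varphi(t\omega)\,dt\ge c>0$ for some $\eps\in(0,1)$ and all $\omega\in S^2$. The function $h(x)=\int_1^\infty t^\eps\varphi(tx)\,dt$ decays rapidly at infinity and satisfies $h(x)\ge c|x|^{-1-\eps}-C$.

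If $\mu\in\K$ has a smooth density, then $\int h\,d\mu=0$, and so $\int_{B_1}|x|^{-1-\eps}d\mu\lesssim1$. By mollification, this estimate holds for all $\mu\in\K$. Translation invariance and \eqref{Equal} give $\kappa\ge1+\eps$.

\paragraph{The bound $\kappa<2$.} Let $F_N(x)=\prod_{i=1}^3\sum_{|n|<N}(1-|n|/N)e^{2\pi\mathrm inx_i}$ be the Fej\'er kernel, and let $A=20N^2$. Consider the Riesz product $\mu=\prod_{j\ge0}F_N(A^jx)$. It is a periodic measure with unit mass on $[0,1)^3$. Its spectrum consists of the finite sums $\sum A^jn_j$ with $|n_j|_\infty<N$, and the corresponding Fourier coefficients are $\prod\hat F_N(n_j)$. Since $\sqrt3N/(A-1)\le\frac1{10N}$, the spectrum lies in $\Sigma$. Hence $e_1\otimes\mu\in\W^\Omega$.

Let $M=\lfloor N^{0.9}\rfloor$, $\delta=3M/N$, and $q=M^{-3}F_M$, so that $0\le q\le1$. By the formula for the coefficients, the functions $q(A^jx)$ are uncorrelated with respect to $\mu$ and have a common mean, which is at least $1-\delta$. By the strong law of large numbers, for $\mu$-almost every $x$ and all large $J$, we have $q(A^jx)\ge\frac12$ for at least $(1-3\delta)J$ indices $j<J$.

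For such an index, each coordinate of $A^jx$ is within $1/M$ of an integer. This leaves at most $(3A/M)^3$ choices for the $(j+1)$-th triple of $A$-adic digits of $x$. The points in question thus lie in at most $2^JA^{3J}(3/M)^{3(1-3\delta)J}$ cubes of side $A^{-J}$ in $[0,1)^3$. Therefore,
\[
\dim\mu\le3-3(1-3\delta)\frac{\log(M/3)}{\log A}+\frac{\log2}{\log A}\longrightarrow1.65,\qquad N\to\infty.
\]
Theorem \ref{Dimension} is proved. By \eqref{Localization}, the space $\W^\Omega$ also contains a finite charge of dimension less than $2$.

\section{Maximal inequalities}\label{S7}
\begin{proof}[Proof of \eqref{Maximal} for $\beta<\kappa$]
Let $\varphi$ be a test function for $N_f(B)$, where $x\in B$ and $r/2<r_B\le r$. Passing to the Fourier transform, one checks that $\scp f\varphi=-4\int_0^\infty\scp{f_t}{t^2\Delta\varphi_t}\,dt/t$. Moreover, $|t^2\Delta\varphi_t|\lesssim\frac trr^dP_r(\cdot-x)$ for $t\le r$, and $|t^2\Delta\varphi_t|\lesssim r^dP_t(\cdot-x)$ for $t\ge r$. Therefore,
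\[
\int\M_\beta f\,d\nu\lesssim\sum_{r\in2^\Z}\bigg(\int_0^r\frac tr\Big(\int|f_t|\,r^\alpha\nu_r\,dx\Big)\frac{dt}t+\int_r^\infty\Big(\frac rt\Big)^\alpha S_1(f,t)\,\frac{dt}t\bigg).
\]
For $t<r$, we have $\nu_{r-t}\in\Fr_\beta$ and $r^\alpha\nu_r\lesssim(r^\alpha\nu_r)^\theta$. So the integral in $x$ is $O((r/t)^{\alpha\theta}S_\theta(f,t))$. Take $\theta$ with $\alpha\theta<1$, sum in $r$, and use \eqref{Besov}.
\end{proof}

In the rest of this section, $\beta=k$ is an integer with $1\le k\le k_-$. We will construct a bounded test function generation by generation, as in Uchiyama's work \cite{Uch}, but with generations defined by stopping times. The weak type estimate in the next lemma is used in the spirit of De Philippis and Rindler \cite{DR} and of \cite{ADHR}.

\begin{Le}\label{Havin}
Let $T\colon L_2(\R^k,\R)\to L_2(\R^k,\R^\ell)$ be a multiplier with a smooth symbol homogeneous of order zero. For any $E\subset\R^k$ of finite measure, there is $g\in L_2$ such that $g=1$ on $E$, $\|Tg\|_{L_\infty}\le C_T$, and $\|g\|_{L_2}\le C_T|E|^{1/2}$.
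\end{Le}
\begin{proof}
By the Hahn--Banach theorem, it suffices to prove
\eq{\label{HavinDual}
\Big|\int u\Big|\lesssim\|h\|_{L_1}+|E|^{\frac12}\|v\|_{L_2}
}
whenever $u=T^*h+v$ vanishes outside $E$, $h\in L_1\cap L_2$, and $v\in L_2$.

Let $\M$ be the operator $\M_k$ on $\R^k$. It is dominated by the Hardy--Littlewood maximal operator. The value $\M T^*h(x)$ is the supremum of $\scp hK$ over the kernels $K=r_B^{-k}T\varphi$, where $\varphi$ is a test function for a ball $B\ni x$. These kernels satisfy $|K(y)-K(y')|\lesssim|y-y'|^{1/2}|x-y|^{-k-1/2}$ when $2|y-y'|\le|x-y|$. Near $B$ this is the H\"older estimate for $T$, and away from $B$ it follows from the bounds on the kernel of $T$. By the Calder\'on--Zygmund theorem, $\M T^*$ is of weak type $(1,1)$. So the open set $U=\{\M u>\lambda\}$ has measure $O(\lambda^{-1}\|h\|_{L_1}+\lambda^{-2}\|v\|_{L_2}^2)$.

Outside $U$ we have $|u|\lesssim\lambda$ almost everywhere. Each function of a Whitney partition of unity on $U$ is a bounded multiple of a test function for a comparable ball that is not contained in $U$. Hence $|\int_Uu|\lesssim\lambda|U|$, and
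\[
\Big|\int u\Big|\lesssim\lambda|E|+\|h\|_{L_1}+\lambda^{-1}\|v\|^2_{L_2}.
\]
Optimization in $\lambda$ gives \eqref{HavinDual}.
\end{proof}

In this section, $\zeta\in C_c^\infty(B_2)$ satisfies $0\le\zeta\le1$ and $\zeta=1$ on $B_1$.

\begin{Le}\label{Annihilator}
There is $C_0\ge2$ with the following property; put $\tau=1/(2C_0^2)$. For any $\eps\in(0,1)$ there is $\eta>0$ such that, for any unit vector $a$ and any balls $B^i$ whose radii satisfy $\sum r_i^k\le\eta$, there exists $\Phi\colon\R^d\to\R^\ell$ with compact support in $B_3$ and $|\Phi|\le C_0$, for which
\begin{enumerate}[1\textup)]
\item $\Phi$ is $(\eps/r_i)$-Lipschitz on each $B^i$\textup;
\item $|a-\tau\Phi|\le1-\frac\tau4\zeta+\eps$ on each $B^i$\textup;
\item $|\scp f\Phi|\le\eps\sup_{R\ge2}R^{-k}N_f(B_R)$ for all $f\in\WW\cap L_1\cap L_2$.
\end{enumerate}
\end{Le}
\begin{proof}
Given a unit vector $a_0$, choose a $k$-dimensional subspace $L$ with $L\cap\Sigma_{a_0}=\{0\}$. There are finitely many $\varphi^s\in\WW^\perp$ with $\sum_s|\hat\varphi^s\cdot a_0|^2>0$ on $L\cap S^{d-1}$. Multiply the function $\sum_s\hat\varphi^s\,\overline{\hat\varphi^s\cdot a_0}$ on $S^{d-1}$ by a suitable smooth even real factor, and extend it to be homogeneous of order zero. We get a symbol $\mm$ such that
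\[
\mm(-\xi)=\overline{\mm(\xi)},\qquad\mm\cdot a_0=1\text{ on }L\setminus\{0\},\qquad\mm(\xi)\cdot\hat f(-\xi)=0\text{ for }f\in\WW\cap L_1.
\]
The last identity follows from the invariance of $\WW$. Let $T$ be the multiplier on $L$ with the symbol $\mm|_L$, so that $\scp{Tg}{a_0}=g$. By compactness, a finite set of vectors $a_0$ suffices to ensure that each $a$ is within $1/(2C_T)$ of one of them. Let $C_0$ be $2$ plus the largest of the corresponding constants $C_T$.

Let $E$ be the projection onto $L$ of the union of the dilated balls $NB^i$, where $N$ is large depending on $\eps$. Then $|E|\lesssim N^k\eta$. Take $g$ from Lemma \ref{Havin}; note that $|g|\le C_T$. Put $G=g\circ\pi_L$ and $w=(Tg)\circ\pi_L$. Let $\mathcal T$ be the multiplier on $\R^d$ with the symbol $(1-\chi)\mm$, where $\chi\in C_c^\infty$ is real, even, and equal to one near the origin. Outside the origin, its kernel satisfies $|\nabla^nK(x)|\lesssim|x|^{-d-n}(1+|x|)^{-M}$ for all $n$ and $M$. Set
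\[
\Psi=\mathcal T(\zeta G),\qquad\Phi=\tilde\zeta\Psi,
\]
where $\tilde\zeta\in C_c^\infty(B_3)$, $0\le\tilde\zeta\le1$, and $\tilde\zeta=1$ on $B_{5/2}$.

We have $\|\mathcal TG-w\|_{L_\infty}\lesssim\|g\|_{L_2}$. The commutator of $\mathcal T$ with $\zeta$ has a kernel bounded by $C|x-y|^{1-d}(1+|x-y|)^{-M}$. By H\"older's inequality,
\[
\|\Psi-\zeta w\|_{L_\infty}\lesssim\|g\|_{L_2}+\|g\|_{L_{2d}}\lesssim|E|^{\frac12}+|E|^{\frac1{2d}}.
\]
Thus $\|\Phi-\zeta w\|_{L_\infty}\le\eps$ for small $\eta$, and in particular $|\Phi|\le C_0$.

Write $\Psi=\mathcal T\zeta+\mathcal T(\zeta(G-1))$. Since $G=1$ on $NB^i$, the function $\Psi$ is smooth on $B^i$, and $|\nabla\Phi|\lesssim1+(Nr_i)^{-1}$ there. This gives the first property. On $B^i$ we also have $\scp wa\ge\frac12$, so $|a-\tau\zeta w|^2\le1-\tau\zeta+\tau^2\zeta^2C_0^2\le1-\frac\tau2\zeta$. This gives the second property.

Finally, $\scp f\Psi=0$ by Plancherel's theorem, so $\scp f\Phi=-\scp f{(1-\tilde\zeta)\Psi}$. The function $(1-\tilde\zeta)\Psi$ and its gradient are $O(|E|^{1/2}(1+|x|)^{-d-2})$. Splitting it over dyadic annuli, we get $|\scp f\Phi|\lesssim|E|^{1/2}\sum_{n\ge1}2^{-n(d+1)}N_f(B_{2^n})$. This gives the third property.
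\end{proof}

We will use the following partition of unity. Given balls $B^i=B_{r_i}(x_i)$ listed in order of non-increasing radii, set
\eq{\label{Partition}
z_i(x)=\min\big(1,(2-|x-x_i|/r_i)_+\big),\qquad\omega_i=\max_{s\le i}z_s-\max_{s<i}z_s,
}
where the empty maximum is zero. Then $\omega_i\ge0$ vanishes outside $2B^i$ and is $(2/r_i)$-Lipschitz. Also, $\sum\omega_i\le1$, with equality on $\bigcup B^i$. Consequently, if a bounded function $v$ satisfies $|v|\le\eps$ and is $(\eps/r_i)$-Lipschitz on each $2B^i$, then
\eq{\label{Error}
|\scp fv|\le\int_{\R^d\setminus\bigcup B^i}|v|\,d|f|+C\eps\sum_iN_f(2B^i).
}

\begin{proof}[Proof of \eqref{Maximal} for $\beta=k$]
Since $\M_kf\le\liminf_{t\to0}\M_kf_t$, we may assume $f\in L_1\cap L_\infty$. We choose a small $\eps<1/8$ below, take $\eta$ from Lemma \ref{Annihilator}, and then take a large $D\ge100/\eps$. Put $\Lambda=D^{k+1}$. The constants $C$ in this proof depend on $d$ only.

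\paragraph{Stopping balls.} Call a ball $j$-heavy if $N_f(B)>\Lambda^jr_B^k$. For each $j$ the radii of such balls are bounded, and for large $j$ there are none. Since $N_f(DB)\ge N_f(B)/D$, the ball $DB$ is $j$-heavy whenever $B$ is $(j+1)$-heavy.

Call a $j$-heavy ball maximal if it is not contained in a $j$-heavy ball of at least twice its radius. By the Vitali lemma, there is a family $\B_j$ of maximal balls such that the balls $3B$, $B\in\B_j$, are disjoint, and each $j$-heavy ball lies in one of the balls $15B$. Set
\[
U_j=\bigcup_{B\in\B_j}15B,\qquad c_j=\Lambda^j\sum_{B\in\B_j}r_B^k\le\|f\|.
\]
Then $U_{j+1}\subset U_j$ and $\{\M_kf>\Lambda^j\}\subset U_j$. Thus, it suffices to prove $\sum c_j\lesssim\|f\|$. By maximality,
\eq{\label{NotHeavy}
N_f(RB)\le\Lambda^j(Rr_B)^k,\qquad B\in\B_j,\quad R\ge2.
}

Call $B'\in\B_{j+1}$ a kid of $B\in\B_j$ if $30B'$ meets $3B$. In this case $r_{B'}\le10r_B/D$, since otherwise the $j$-heavy ball $DB'$ would contain $B$ and violate its maximality. Hence each $B'$ is a kid of at most $C$ balls. Call $B$ sparse if its kids satisfy $\sum(30r_{B'})^k\le\eta r_B^k$. The other balls contribute at most $Cc_{j+1}/(\eta\Lambda)$ to $c_j$.

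\paragraph{Test functions.} Fix $j_0$ and put $u_{j_0}=0$. We construct functions $u_j\colon\R^d\to\R^\ell$, $j\ge j_0$, such that $|u_j|\le1$ and $u_j$ is $(\eps/r_B)$-Lipschitz on $30B$ for each $B\in\B_j$.

Suppose $u_j$ is given and $B\in\B_j$ is sparse. Write the value of $u_j$ at the center of $B$ as $s_Ba$, where $|a|=1$ and $0\le s_B\le1$. Apply Lemma \ref{Annihilator}, rescaled from $B_1$ to $B$, to the vector $a$ and the balls $30B'$, where $B'$ runs over the kids of $B$. Call the result $\Phi^B$. Let $\varphi^B$ be a test function for $B$ with $\scp f{\varphi^B}>\Lambda^jr_B^k$. Define
\[
\tilde u=u_j+\sum_{B\text{ sparse}}\Big(\frac\tau4\varphi^B-\tau s_B\Phi^B\Big),\qquad u_{j+1}=\frac{\tilde u}{\max(1,|\tilde u|)}.
\]
The summands have disjoint supports and are bounded by one.

Let $B'\in\B_{j+1}$. The ball $DB'$ lies in $15B$ for some $B\in\B_j$, so $u_j$ is $15\eps/(Dr_{B'})$-Lipschitz on $30B'$. On the same ball, the sum is Lipschitz with constant $(10/D+\eps/30)/r_{B'}$. Hence $\tilde u$ and $u_{j+1}$ are $(\eps/r_{B'})$-Lipschitz on $30B'$, as required.

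Moreover, $|\tilde u|\le1+4\eps$ on $30B'$. Indeed, on $3B$ with $B$ sparse, we have $|u_j-s_Ba|\le3\eps$, and $|\varphi^B|$ does not exceed the rescaled $\zeta$; it remains to use the second property in Lemma \ref{Annihilator}. Elsewhere $\tilde u=u_j$.

\paragraph{Summation.} The function $u_{j+1}-\tilde u$ is bounded by one and vanishes outside $U_j$. On each $30B'$, it is bounded by $4\eps$ and is $(2\eps/r_{B'})$-Lipschitz. By \eqref{Error} for the balls $15B'$ and by \eqref{NotHeavy},
\[
|\scp f{u_{j+1}-\tilde u}|\le|f|(U_j\setminus U_{j+1})+C\eps c_{j+1}.
\]
The third property in Lemma \ref{Annihilator} and \eqref{NotHeavy} give $|\scp f{\Phi^B}|\le\eps\Lambda^jr_B^k$. Altogether,
\[
\scp f{u_{j+1}-u_j}\ge\frac\tau8c_j-C\Big(\eps+\frac1{\eta\Lambda}\Big)c_{j+1}-|f|(U_j\setminus U_{j+1}).
\]
Choose $\eps$, and then $D$, so that $C(\eps+1/(\eta\Lambda))\le\tau/16$. Summing over $j\ge j_0$, we get $\frac\tau{16}\sum_{j\ge j_0}c_j\le2\|f\|$. It remains to let $j_0\to-\infty$.
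\end{proof}

\section{Atomic decomposition}\label{S8}
We finish the proof of Theorem \ref{Endpoint} by adapting the Calder\'on--Zygmund construction of atoms in the Hardy class. The unit ball of $DS_\beta$ is weak-$*$ closed, so it suffices to apply the next proposition to the coordinates of $f_t$.

\begin{St}
Let $0<\beta\le d$ and let $f\in L_1\cap L_\infty$ be scalar. Then
\[
\|f\|_{DS_\beta}\lesssim\|f\|+\sup_{\nu\in\Fr_\beta}\int\M_\beta f\,d\nu.
\]
\end{St}
\begin{proof}
Assume the right hand side equals one. Let $H$ be the dyadic Hausdorff content of dimension $\beta$, and let $\Lambda$ be a large dimensional constant. By Adams' duality theorem \cite{Adams}, every non-negative lower semicontinuous function $F$ satisfies $\int_0^\infty H\{F>\lambda\}\,d\lambda\lesssim\sup_{\nu\in\Fr_\beta}\int F\,d\nu$. Hence $\sum_j\Lambda^jH\{\M_\beta f>\Lambda^j\}\lesssim1$.

\paragraph{Coverings.} For a cube $Q$, let $B_Q$ be the concentric ball of radius $Kl(Q)$, where $K=K(d)$ is large. We define open sets $V_j$ and families $\Q_j$ by downward induction; both are empty for large $j$. Set
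\[
V_j=\{\M_\beta f>\Lambda^j\}\cup\bigcup_{Q'\in\Q_{j+1}}2B_{Q'},
\]
and let $\Q_j$ consist of the maximal dyadic cubes $Q$ with $H(V_j\cap Q)=l(Q)^\beta$. If a dyadic cube $R$ strictly contains such a cube, then $H(V_j\cap R)<l(R)^\beta$, and so $H(V_j\cap R)$ equals the sum of the same quantities over the dyadic children of $R$. By induction, for any dyadic $R$,
\eq{\label{Packing}
\sum_{Q\in\Q_j,\ Q\subset R}l(Q)^\beta\le H(V_j\cap R)\le l(R)^\beta.
}
In particular, $H(V_j)\le H\{\M_\beta f>\Lambda^j\}+CH(V_{j+1})$. Taking $\Lambda\ge2C$, we obtain
\eq{\label{Total}
\sum_j\Lambda^j\sum_{Q\in\Q_j}l(Q)^\beta\lesssim1.
}

Let $\omega^j_Q$ be the partition \eqref{Partition} for the balls $B_Q$, $Q\in\Q_j$, and put $\chi^j=1-\sum_Q\omega^j_Q$. A ball $B\subset V_j$ contains a dyadic cube of side at least $cr_B$. That cube lies in some $\tilde Q\in\Q_j$, and then $B\subset B_{\tilde Q}$. Consequently,
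\eq{\label{Vanish}
B\subset V_j\quad\Longrightarrow\quad\chi^j=0\text{ on }B,\quad\text{and}\quad\omega^j_Q=0\text{ on }B\text{ whenever }l(Q)<cr_B.
}
If $\omega^j_Q\not\equiv0$, then by \eqref{Vanish} a fixed dilate of $B_Q$ is not contained in $V_j$. Therefore,
\eq{\label{CubeBound}
N_f(2B_Q)\lesssim\Lambda^jl(Q)^\beta.
}

We claim that for every ball $B$,
\eq{\label{Good}
N_{f\chi^j}(B)\lesssim\Lambda^jr_B^\beta.
}
If $B\subset V_j$, the left hand side is zero. Otherwise, $N_f(B)\le\Lambda^jr_B^\beta$. The function $1-\sum_{l(Q)\ge r_B}\omega^j_Q$ is $r_B^{-1}$-Lipschitz by \eqref{Partition}, so it contributes $O(N_f(B))$. The smaller cubes are estimated by \eqref{CubeBound} and \eqref{Packing}.

\paragraph{Atoms.} Let $u_Q$ be the uniform probability measure on $Q$, and set
\[
g^j=f\chi^j+\sum_{Q\in\Q_j}\scp f{\omega^j_Q}u_Q.
\]
By \eqref{Packing}, the measure $\sum_{Q\in\Q_j}l(Q)^\beta u_Q$ is a bounded multiple of an element of $\Fr_\beta$. So $N_{g^j}(B)\lesssim\Lambda^jr_B^\beta$ for all $B$, and $\|g^j\|\lesssim1$. Thus, $g^j\to0$ weak-$*$ as $j\to-\infty$, while $g^j=f$ for large $j$.

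By \eqref{Vanish}, $\chi^j$ vanishes on all the balls $2B_{Q'}$, $Q'\in\Q_{j+1}$. Hence $g^{j+1}-g^j=\sum_{Q\in\Q_j}b^j_Q$, where
\[
b^j_Q=f\omega^j_Q\chi^{j+1}+\sum_{Q'\in\Q_{j+1}}\scp f{\omega^j_Q\omega^{j+1}_{Q'}}u_{Q'}-\scp f{\omega^j_Q}u_Q.
\]
This charge has zero mean. By \eqref{Vanish}, only cubes with $l(Q')\lesssim l(Q)$ occur in the sum. So $b^j_Q$ is supported in a fixed dilate of $Q$, and the coefficient of $u_{Q'}$ is $O(\Lambda^jl(Q')^\beta)$ by \eqref{CubeBound}. Using \eqref{Good} and \eqref{Packing}, we get
\[
N_{b^j_Q}(B)\lesssim\Lambda^jr_B^\beta\ \text{ for all }B,\qquad\|b^j_Q\|\lesssim\lambda^j_Q:=\Lambda^jl(Q)^\beta+\int\omega^j_Q\chi^{j+1}|f|.
\]
Splitting the Gaussian over dyadic annuli turns the first bound into $|e^{t\Delta}b^j_Q|\lesssim\Lambda^jt^{(\beta-d)/2}$. Thus, $b^j_Q/(C\lambda^j_Q)$ is a $\beta$-atom. Finally, $\sum_{j,Q}\omega^j_Q\chi^{j+1}=\sum_j(\chi^{j+1}-\chi^j)\le1$, and \eqref{Total} gives $\sum_{j,Q}\lambda^j_Q\lesssim1$.
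\end{proof}

\end{document}
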